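\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[The exponent $6/5$ for $\GL(3)\times\GL(2)$]
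{The exponent $6/5$ for $\GL(3)\times\GL(2)$ $L$-functions, uniformly in the archimedean parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ and $f$ be Hecke--Maass cusp forms for $\SL(3,\Z)$ and $\SL(2,\Z)$, and let $t_f$ be the spectral parameter of $f$. We show that for all real $t$,
\[ L(1/2+it,\phi\times f)\ll_{\phi,\varepsilon}(t_f+|t|)^{6/5+\varepsilon}, \]
which lowers Huang's exponent $27/20$. Our estimate is subconvex as soon as $||t|-t_f|\geq(t_f+|t|)^{1/3+\varepsilon}$. It also holds for holomorphic $f$, and it is explicit in the spectral parameters of $\phi$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

To solve the subconvexity problem for an $L$-function is to save a power of the conductor over the bound given by the Phragm\'en--Lindel\"of principle. For $\GL(1)$ and $\GL(2)$ this has been done in all aspects (see \cite{MV}), and Jutila and Motohashi \cite{JM} obtained the exponent $1/3$ for $\GL(2)$ when $t$ and the spectral parameter vary together. We study the corresponding uniform problem for $\GL(3)\times\GL(2)$, and we let the $\GL(3)$ form vary as well.

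Throughout, $\phi$ is a Hecke--Maass cusp form for $\SL(3,\Z)$ with Hecke eigenvalues $A(m,n)$ and Langlands parameters $\alpha_1,\alpha_2,\alpha_3$, and $f$ is a Hecke cusp form for $\SL(2,\Z)$ with Hecke eigenvalues $\lambda_f(n)$. Either $f$ is a Maass form with spectral parameter $t_f>0$, or $f$ is holomorphic of weight $k$ and $t_f=i(k-1)/2$. The series
\[ L(s,\phi\times f)=\sum_{m,n\geq1}\frac{A(m,n)\lambda_f(n)}{(m^2n)^s},\qquad \Re(s)>1, \]
extends to an entire function. For $t\in\R$ put
\[ T=1+\max_\pm|t\pm t_f|,\qquad U=1+\min_\pm|t\pm t_f|,\qquad \nu=1+\max_j|\alpha_j|. \]
In this notation the convexity bound gives
\begin{equation}\label{eq:convex}
 L(1/2+it,\phi\times f)\ll_\varepsilon\big((T+\nu)(U+\nu)\big)^{3/4+\varepsilon}.
\end{equation}

We recall earlier results, in all of which $\phi$ is fixed. For self-dual $\phi$ and $t=0$, Li \cite{Li} obtained the bound $T^{11/8+\varepsilon}$ from a first moment. After several refinements, Lin, Nunes and Qi \cite{LNQ} reached $T^{6/5+\varepsilon}$. This method rests on the non-negativity of central values, so it needs both hypotheses.

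General $\phi$ has been treated by the delta method. For fixed $f$, Munshi \cite{Munshi} broke convexity in the $t$ aspect, and Lin and Sun \cite{LinSun} obtained the exponent $27/20$. Kumar \cite{Kumar} broke convexity for $t=0$ and varying $f$. Huang \cite{Huang} then proved the bound $T^{27/20+\varepsilon}$ for all $t$ and all Maass forms $f$. More precisely, he showed that
\begin{equation}\label{eq:Huang}
 L(1/2+it,\phi\times f)\ll_{\phi,\varepsilon}
 \begin{cases} T^{7/8+\varepsilon}U^{19/40}, & U\geq T^{5/6},\\
 T^{57/56+\varepsilon}U^{17/56}, & T^{3/5}\leq U\leq T^{5/6},\end{cases}
\end{equation}
which is subconvex for $U\geq T^{3/5+\varepsilon}$. Very recently Han \cite{Han} obtained the exponent $9/7$ at $t=0$, and remarked that his method should give it uniformly in $t$.

Our result is as follows.

\begin{theorem}\label{thm:main}
For all $\phi$, $f$ and $t$ as above, we have
\begin{equation}\label{eq:main}
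 L(1/2+it,\phi\times f)\ll_\varepsilon (T\nu)^\varepsilon\Big(T^{9/10}U^{3/10}+\nu^{3/2}(T/U)^{3/4}\Big),
\end{equation}
where the implied constant depends on $\varepsilon$ alone. In particular,
\begin{equation}\label{eq:uniform}
 L(1/2+it,\phi\times f)\ll_{\phi,\varepsilon}T^{9/10+\varepsilon}U^{3/10}\ll(|t_f|+|t|)^{6/5+\varepsilon}.
\end{equation}
\end{theorem}

\begin{remark}
Thus the exponent of \cite{LNQ} holds without self-duality and on the whole critical line. The bound \eqref{eq:uniform} is stronger than \eqref{eq:Huang} in both ranges, and it is subconvex for $U\geq T^{1/3+\varepsilon}$. For $U\leq T^{1/3}$ we do not improve on \eqref{eq:convex}.
\end{remark}

\begin{remark}
The form $\phi$ may grow quickly at no cost. If $U\asymp T$, which is the case when $t=0$ or $f$ is holomorphic, then \eqref{eq:main} reads
\[ L(1/2+it,\phi\times f)\ll_\varepsilon (T^{6/5}+\nu^{3/2})^{1+\varepsilon}. \]
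So the exponent $6/5$ persists up to $\nu=T^{4/5}$, and subconvexity up to $\nu=T^{1-\varepsilon}$. For arbitrary $U$, the bound $T^{6/5+\varepsilon}$ holds uniformly for $\nu\leq T^{3/5}$: use \eqref{eq:main} if $U\geq T^{3/5}$, and \eqref{eq:convex} otherwise.
\end{remark}

\begin{remark}
We work with the Rankin--Selberg period rather than with a delta method. Bounding a period by thickening the cycle and using an $L^2$-norm is in the spirit of Bernstein and Reznikov \cite{BR}. Microlocalized test vectors come from Nelson and Venkatesh \cite{NV}. Their construction in the Kirillov model, and the reduction of subconvexity to counting the returns of a cycle to a thin tube, are due to Nelson \cite{Nelson1,Nelson2}; see also Marshall \cite{Marshall} and Yang \cite{Yang}. In those works the saving comes from an amplifier. We use none. Our saving comes from placing the $\GL(3)$ vector at a frequency much lower than $T$, and from a count of returns that is sharp on average when $U\asymp T$.
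\end{remark}

\subsection{Sketch of the proof}
Suppose that $U\asymp T$ and that $\phi$ is fixed. Let $R<T$, and put $\delta=R^{-1/2}$ and $B=(T/R)^2$. We choose unit vectors $\Phi$ and $\Psi$ in the representations attached to $\phi$ and $f$, and a unipotent matrix $g_0$ of size $B$, such that
\[ |L(1/2+it,\phi\times f)|\approx RB\,\Big|\int_{\SL(2,\Z)\backslash\GL(2,\R)^+}\Phi(hg_0^{-1})\Psi(h)\,\dd h\Big|. \]
The vector $\Phi$ oscillates at the frequency $R\xi$, where $\xi$ is a regular $3\times3$ matrix. Hence $|\Phi|$ is essentially constant on tubes which have length $1$ along the centralizer of $\xi$ and width $\delta$ in the other directions. If each tube meets at most $\cN$ sheets of the cycle, then Cauchy's inequality bounds the integral by $\cN^{1/2}/(B\delta)$. This gives $|L|^2\ll R^3\cN$.

A comparison of volumes predicts that $\cN\approx1+B^2\delta^2$. Seen from one sheet, a second one is described by integers $a,b$, a vector $v$ in a plane lattice and a vector $w$ in the dual lattice, with $ab+w\cdot v=1$. There are about $B^3$ pairs $(v,w)$, and the divisor bound takes care of $a$ and $b$. Now $|\Psi|$ is almost invariant under a two-parameter group, so we may average over that group. A Jacobian computation shows that a given quadruple $(a,b,v,w)$ contributes for a proportion $\delta^2/B$ of the parameters. This confirms the prediction on average. We obtain $|L|^2\ll R^3+T^4/R^2$, and take $R=T^{4/5}$.

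\subsection{Plan for this paper}
Section \ref{sec:prelim} collects standard facts. The vectors are constructed in \S\ref{sec:vectors}. In \S\ref{sec:sobolev} we pass from the period to a counting problem, which is treated in \S\ref{sec:near} and \S\ref{sec:far}. The pieces are put together in \S\ref{sec:proof}.

\medskip\noindent\textbf{Notation.}
The value of $\varepsilon>0$ may change from line to line. From now on, implied constants do not depend on $\phi$, $f$ or $t$. We write $e(z)=e^{2\pi iz}$ and $\dd^\times y=\dd y/|y|$. The group $H=\GL(2,\R)$ is embedded in the upper left corner of $\GL(3,\R)$, and $H^+$ is its identity component. We put
\[ n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \bar n(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix}, \]
and $N=n(\R)$. For $h=n(x)z\,a(y)\bar n(r)$ we take $\dd h=|y|^{-1}\dd x\,\dd^\times z\,\dd^\times y\,\dd r$. The elementary matrices are denoted by $E_{ij}$. Groups act on functions by right translation, and Lie algebras by right differentiation.

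\section{Preliminaries}\label{sec:prelim}

\subsection{The parameters}
We shall use a small absolute constant $c_0$ and large absolute constants $C_0,C_1,C_2,C_3$, chosen in this order. Put
\[ R=\max(T^{1/10}U^{7/10},C_0\nu),\qquad \delta=R^{-1/2},\qquad u=U/R,\qquad M=(T/U)^{3/2}. \]
Then \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:goal}
 L(1/2+it,\phi\times f)\ll (T\nu)^\varepsilon(R^3M)^{1/2}.
\end{equation}
If $u\leq C_3$, then $T+\nu\ll RT/U$ and $U+\nu\ll R$, so \eqref{eq:goal} follows from \eqref{eq:convex}. \emph{We assume from now on that $u>C_3$.} In particular $\nu\leq R\leq U$.

Let $\beta=2\pi iR$, and define a real polynomial
\[ Q=x^2+Q_1x+Q_0\qquad\text{by}\qquad \beta Q_1=2it,\quad \beta^2Q_0=t_f^2-t^2. \]
Put $B=|Q_0|$. Since $R\geq T^{1/10}U^{7/10}\geq U^{4/5}$, we have
\begin{equation}\label{eq:sizes}
 B\asymp \frac{TU}{R^2}=u^2M^{2/3},\qquad Q_1\ll \frac Bu,\qquad \delta\leq u^{-2},\qquad B^2\delta^2\ll M.
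\end{equation}

\subsection{Automorphic forms}
By \cite{XLi}, the quantities $L(1+\varepsilon,f\times f)$, $L(1+\varepsilon,\phi\times\tilde\phi)$ and $\operatorname{Res}_{s=1}L(s,\phi\times\tilde\phi)$ are all $O(T^\varepsilon)$. Cauchy's inequality and the functional equation therefore give
\begin{equation}\label{eq:edge}
 L(1/2+it+s,\phi\times f)\ll
 \begin{cases}T^\varepsilon, & \Re s=1/2+\varepsilon,\\
 T^\varepsilon(TU)^{3/2+3\varepsilon}(1+|s|)^{4}, & \Re s=-1/2-\varepsilon.\end{cases}
\end{equation}

Let $\Pi$ be the space of smooth vectors in the representation of $\GL(3,\R)$ generated by $\phi$. Let $\pi$ be the corresponding space for $f$, twisted by $|\det|^{it}$. Their elements are functions on $\GL(3,\Z)\backslash\GL(3,\R)/\R^\times$ and on $\GL(2,\Z)\backslash H$ respectively. With $d_R=\diag(R^2,R)\in H$, we attach to $\Phi\in\Pi$ and $\Psi\in\pi$ the Whittaker functions
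\[ W_\Phi(g)=\int_{[0,1]^3}\Phi(nd_Rg)e(-n_{12}-n_{23})\,\dd n,\qquad
 W_\Psi(h)=\int_0^1\Psi(n(x)d_Rh)e(x)\,\dd x, \]
where $n$ runs over upper triangular unipotent matrices. Thus $W_\Phi(ng)=e(R(n_{12}+n_{23}))W_\Phi(g)$.

We use three standard facts. First, by \cite[Proposition 5]{Jacquet}, every smooth function $W$ on $H$ which is compactly supported modulo $N$ and satisfies $W(n(x)h)=e(Rx)W(h)$ is equal to $W_\Phi|_H$ for some $\Phi\in\Pi$. Second, by Rankin--Selberg theory \cite{JS},
\begin{equation}\label{eq:norm3}
 \|\Phi\|^2:=\int_{\SL(3,\Z)\backslash\SL(3,\R)}|\Phi|^2\asymp R^{-1}\operatorname*{Res}_{s=1}L(s,\phi\times\tilde\phi)\int_{N\backslash H}|W_\Phi|^2 .
\end{equation}
Third, inserting the Fourier expansion of $\Phi$ and unfolding (see \cite[Chapter 12]{Goldfeld}) gives
\begin{equation}\label{eq:RS}
 \int_{\SL(2,\Z)\backslash H^+}\Phi(h)\Psi(h)(\det h)^s\,\dd h
 =R^{3s-1}L(1/2+it+s,\phi\times f)\int_{N\backslash H}W_\Phi W_\Psi|\det|^s .
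\end{equation}
The left side converges absolutely for every $s$. The powers of $R$ in \eqref{eq:norm3} and \eqref{eq:RS} come from $d_R$.

On $\pi$ we use the invariant norm $\|\Psi\|^2=\int_{\R^\times}|W_\Psi(a(y))|^2\dd^\times y$. The central character and the Casimir eigenvalue of $\pi$ are expressed by
\begin{equation}\label{eq:cas2}
 E_{11}+E_{22}=\beta Q_1,\qquad E_{12}E_{21}=-q(E_{11}-\tfrac12),\qquad E_{21}E_{12}=-q(E_{11}+\tfrac12),
\end{equation}
where $q(E)=(E-it)^2+t_f^2=E^2-\beta Q_1E+\beta^2Q_0$. In the Kirillov model $\Psi\mapsto W_\Psi(a(y))$, we have $E_{11}=y\partial_y$ and $E_{12}=-\beta y$. Composing this model with the Weyl element, a dilation, and multiplication by a unitary character, we get a second isometric model in $L^2(\R^\times,\dd^\times\kappa)$, in which
\[ E_{11}=-\kappa\partial_\kappa,\qquad E_{21}=\beta Q_0\kappa. \]
We call it the \emph{opposite model}. Both models consist of smooth functions and contain $C_c^\infty(\R^\times)$.

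\subsection{Plane lattices}
The \emph{height} of a lattice in a Euclidean plane is its covolume divided by the squared length of a shortest non-zero vector. It is $\gg1$. The dual lattice is a rotated and dilated copy of the lattice, so it has the same height.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a plane lattice. Let $\mathcal R_1,\mathcal R_2$ be homothetic rectangles centred at $0$, whose areas are $n_1$ and $n_2$ times the covolume. Let $\hgt$ be the height of $\Lambda$ for a Euclidean structure in which they are squares.
\begin{itemize}
\item[(i)] $\mathcal R_1$ contains $O(n_1+(n_1\hgt)^{1/2})$ non-zero points of $\Lambda$. Any translate of $\mathcal R_1$ contains $O((1+n_1)\hgt^{1/2})$ points.
\item[(ii)] $\mathcal R_1\times\mathcal R_2$ contains $O((n_1n_2)^{1/2}\hgt)$ bases of $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the covolume is $1$, so that the successive minima are $\lambda=\hgt^{-1/2}$ and $\asymp1/\lambda$. Then (i) follows by using a reduced basis. For (ii), we may assume that $\lambda^2\ll n_1\leq n_2$. A primitive $v\in\mathcal R_1$ can be completed to a basis by $O(n_2^{1/2}/|v|)$ vectors of $\mathcal R_2$. There are $O(1+r^2)$ primitive vectors of length at most $r$. So the total is $\ll n_2^{1/2}(n_1^{1/2}+1/\lambda)\ll(n_1n_2)^{1/2}\lambda^{-2}$.
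\end{proof}

For $h\in H^+$ let $\Lambda_h=h^{-1}\Z^2$. We write $\Ht(h)$ for any sum of $O(\log T)$ heights of $\Lambda_h$, taken for Euclidean structures which are independent of $h$ and differ from the standard one by factors $T^{O(1)}$. For $\Delta>0$, we write $H_\Delta$ for a set of the form $\{h\in\SL(2,\Z)\backslash H^+:\Delta\det h\asymp1\}$.

\begin{lemma}\label{lem:cusp}
Let $\Psi\in\pi$ satisfy $\|\Psi\|\leq Y$ and $\|E_{ij}\Psi\|\leq T^{O(1)}Y$ for all $i,j\leq2$. Then
\[ \int_{H_\Delta}|\Psi(h)|^2\Ht(h)\,\dd h\ll T^\varepsilon Y^2. \]
\end{lemma}

\begin{proof}
The integrand is invariant under the centre, and the hypotheses are stable under translation by elements of $\SL(2,\R)$ of norm $T^{O(1)}$. So it suffices to integrate over $\SL(2,\Z)\backslash\SL(2,\R)$ and to treat the standard height. This height is at most a constant times the Eisenstein series $E(\cdot,1+\varepsilon)$. By unfolding, the integral is
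\[ \ll\sum_{n\geq1}\frac{|\lambda_f(n)|^2}{n^{1+\varepsilon}}\int_{\mathrm{SO}(2)}\int_{\R^\times}|W_{k\Psi}(a(y))|^2|Ry|^\varepsilon\,\dd^\times y\,\dd k. \]
By H\"older's inequality, the inner integral is at most $\|\Psi\|^{2-\varepsilon}\|E_{12}k\Psi\|^\varepsilon$.
\end{proof}

\section{Choosing the test vectors}\label{sec:vectors}

\subsection{The vector on $\GL(3)$}
Let $\mathbf E$ be the $3\times3$ matrix whose $(j,i)$ entry is the operator $E_{ij}$. For $k=2,3$, the symmetrization of $\tr\mathbf E^k$ acts on $\Pi$ by a scalar $\gamma_k\ll\nu^k$. By unitarity $\gamma_k/\beta^k$ is real. Hence there is a real polynomial $P=x^3+p_2x+p_3$ whose companion matrix
\[ \xi=\begin{pmatrix}0&0&-p_3\\1&0&-p_2\\0&1&0\end{pmatrix} \]
satisfies $\beta^k\tr\xi^k=\gamma_k$ for $k=2,3$. As $R\geq C_0\nu$, we have $|p_2|,|p_3|\leq1$.

We call $\Phi\in\Pi$ a \emph{packet} if
\[ W_\Phi(z\,a(y)\bar n(r))=V\Big(\frac{z-1}\delta,\frac{y-1}\delta,\frac r\delta\Big) \]
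with $V$ in a bounded subset of $C_c^\infty(\R^3)$, and $W_\Phi$ vanishes on the remaining cosets in $N\backslash H$. The bounded subset must be independent of $\phi$, $f$ and $t$. By \eqref{eq:norm3}, a packet satisfies
\begin{equation}\label{eq:packet}
 \|\Phi\|^2\ll T^\varepsilon\delta^3/R .
\end{equation}
For a real $3\times3$ matrix $Y$, let $\widetilde Y$ denote the operator $Y-\beta\tr(\xi Y)$ on $\Pi$.

\begin{lemma}\label{lem:packet}
The operators $\delta\widetilde{E_{ij}}$, $\widetilde{\xi}$ and $\widetilde{\xi^2}$ map packets to packets. Here $\xi^2$ is the square of the matrix $\xi$.
\end{lemma}

\begin{proof}
Put $e_{ij}=E_{ij}/\beta$. We claim that for each bounded matrix $Y$ there is a non-commutative polynomial $q_Y$ in $e_{11},e_{22},e_{21}$ such that
\begin{equation}\label{eq:qY}
 (YW)(1)=\beta\,(q_YW)(1)\qquad\text{for all Whittaker functions $W$ of $\Pi$}.
\end{equation}
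Moreover, $q_Y$ is linear in $Y$, has bounded degree and coefficients, and has constant term $\tr(\xi Y)+O(1/R)$.

This is clear for $E_{11},E_{22},E_{21}$, and for $E_{33}$, which acts as $-E_{11}-E_{22}$. For $E_{12},E_{23},E_{13}$ we take $q_Y=1,1,0$. For the two remaining cases, consider the symmetrizations of $\beta^{-k}\tr\mathbf E^k$. Reorder each monomial so that the strictly upper triangular generators come first and the diagonal ones last. Each commutator lowers the degree and brings a factor $1/\beta$. On evaluating at $1$, the leading factors $e_{12},e_{23},e_{13}$ become $1,1,0$. All monomials have weight zero for the diagonal torus, so we obtain
\[ \tr(\xi^2)W(1)=((2e_{32}+r_1)W)(1),\qquad \tr(\xi^3)W(1)=((3e_{31}+e_{32}r_2+r_3)W)(1). \]
Here the $r_j$ are polynomials in $e_{11},e_{22},e_{21}$ with bounded coefficients and constant terms $O(1/R)$. The first identity gives $q_{E_{32}}$. The second, together with the first applied to $r_2W$, gives $q_{E_{31}}$. Their constant terms are $-p_2+O(1/R)$ and $-p_3+O(1/R)$, as claimed.

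Apply \eqref{eq:qY} to the translate of $W$ by $h\in H$. This gives
\[ (YW)(h)=\beta\big((\Ad(h^{-1})q_{\Ad(h)Y})W\big)(h). \]
So $Y$ acts on $W|_H$ by a differential operator, and does not enlarge its support. For lower triangular $h$ near $1$, the operator $Y/\beta$ is a polynomial in $e_{11},e_{22},e_{21}$ whose coefficients are uniformly smooth in $h$. Its constant term at $h=1$ is $\tr(\xi Y)+O(1/R)$. Each of $e_{11},e_{22},e_{21}$ is tangent to the lower triangular group and maps a packet to $\delta$ times a packet, because $1/(R\delta)=\delta$. Multiplication by a smooth function that is $O(1/R)$ at $h=1$ does the same. Since $R\delta^2=1$, it follows that $\delta\widetilde Y$ preserves packets.

Finally, write $\mathbf E=\beta\xi+\widetilde{\mathbf E}$ in the symmetrization of $\tr\mathbf E^k$. The constant term is $\gamma_k$ and the linear term is $k\beta^{k-1}\widetilde{\xi^{k-1}}$. Hence $\widetilde{\xi^{k-1}}$ is a combination of products of $j$ operators $\delta\widetilde{E_{ab}}$, with $2\leq j\leq k$ and with coefficients $\ll R^{1-j}\delta^{-j}\leq1$.
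\end{proof}

\subsection{The vector on $\GL(2)$}
Fix a real $V_0\in C_c^\infty(-1,1)$ with $V_0(0)=1$. Let $\Psi_0\in\pi$ have the Kirillov function $V_0((y-1)/\delta)$, and let $K(\kappa)$ be its image in the opposite model. By \eqref{eq:cas2}, multiplication by $\kappa$ corresponds in the Kirillov model to
\[ \frac1y\bigg(1-\frac{Q_1}{\beta Q_0}\Big(y\partial_y-\frac12\Big)+\frac1{\beta^2Q_0}\Big(y\partial_y-\frac12\Big)^2\bigg). \]
Using \eqref{eq:sizes}, we deduce that
\begin{equation}\label{eq:K}
 \|K\|\asymp\delta^{1/2},\qquad \|(\kappa-1)K\|\ll\delta^{3/2},\qquad \|(\kappa\partial_\kappa)^jK\|\ll_j\delta^{1/2-j}.
\end{equation}
We can therefore fix $V_1\in C_c^\infty(\R)$, with values in $[0,1]$, such that $\omega(\kappa)=V_1((\kappa-1)/\delta)$ satisfies $\|\omega K\|^2\asymp\delta$. Put $\chi(\kappa)=\exp(\beta Q_1(\log\kappa-\kappa))$, which has modulus one.

From now on, $\Psi\in\pi$ is the vector given by $\overline\chi\omega K$ in the opposite model, and $\Phi\in\Pi$ is the packet with
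\[ W_\Phi(z\,a(y)\bar n(r))=zy\,\omega(z)V_0\Big(\frac{y-1}\delta\Big)V_0\Big(\frac r\delta\Big). \]
We also put
\[ g_0=\begin{pmatrix}1&0&Q_0\\0&1&Q_1\\0&0&1\end{pmatrix},\qquad
 \eta=\begin{pmatrix}0&-Q_0\\1&-Q_1\end{pmatrix},\qquad
 h_\theta=\exp\Big(\theta_0+\theta_1\frac\eta{Q_0}\Big)\in H^+\quad(\theta\in[0,1]^2). \]

\begin{lemma}\label{lem:flow}
There is $\Psi'\in\pi$ such that $\Psi$ and $\Psi'$ satisfy the hypotheses of Lemma \ref{lem:cusp} with $Y\ll\delta^{1/2}$, and
\[ |\Psi(h)|^2\ll\int_{[0,1]^2}\big(|\Psi(hh_\theta)|^2+|\Psi'(hh_\theta)|^2\big)\,\dd\theta\qquad(h\in H). \]
\end{lemma}

\begin{proof}
Let $\mu=\beta(2Q_0-Q_1^2)$ and $\Psi'=Q_0^{-1}(\eta-\mu)\Psi$. The number $\mu$ is purely imaginary, and $|\Psi|$ and $|\Psi'|$ are invariant under the centre. So the inequality is Sobolev's inequality for the function $\theta_1\mapsto e^{-\mu\theta_1/Q_0}\Psi(hh_\theta)$.

Put $D=E_{11}+1/2$. By \eqref{eq:cas2}, in the opposite model we have
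\[ \eta-\mu=\beta Q_0\frac{(\kappa-1)^2}\kappa+\frac1{\beta\kappa}\big(D+\beta Q_1(\kappa-1)\big)D-\frac{Q_1}2 . \]
As operators, $\chi D\overline\chi=D-\beta Q_1(\kappa-1)$. Hence
\[ \chi(\eta-\mu)\overline\chi=\beta Q_0\frac{(\kappa-1)^2}\kappa+\frac1{\beta\kappa}D\big(D-\beta Q_1(\kappa-1)\big)-\frac{Q_1}2 . \]
Applying this to $\omega K$ and using \eqref{eq:K}, we get
\[ \|\Psi'\|\ll B^{-1}\big(RB\delta^2+R^{-1}\delta^{-2}+|Q_1|\big)\delta^{1/2}\ll\delta^{1/2}. \]
The crude bounds for $E_{ij}\Psi$ and $E_{ij}\Psi'$ also follow from \eqref{eq:cas2} and \eqref{eq:K}.
\end{proof}

\subsection{The archimedean integral}
Define the entire function
\[ Z(s)=\int_{N\backslash H}W_\Phi(hg_0^{-1})W_\Psi(h)|\det h|^s\,\dd h. \]

\begin{lemma}\label{lem:Z}
We have $|Z(0)|\gg\delta/(RB)$, and $Z(s)\ll\delta/(RB)$ for $|\Re s|\leq1$.
\end{lemma}

\begin{proof}
For $h=z\,a(y)\bar n(r)$ with $z>0$, we have
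\[ W_\Phi(hg_0^{-1})=e^{-\beta z(Q_0r+Q_1)}W_\Phi(h),\qquad W_\Psi(h)=z^{\beta Q_1}W_{\bar n(r)\Psi}(a(y)). \]
The $y$-integral in $Z(s)$ is the inner product of $\bar n(r)\Psi$ with the vector whose Kirillov function is $y^{\bar s}V_0((y-1)/\delta)$. Let $K_s$ be that vector in the opposite model, so that $K_0=K$ and $\|K_s\|\ll\delta^{1/2}$. In this model $\bar n(r)$ is multiplication by $e(RQ_0r\kappa)$. Carrying out the $r$-integral, we find that
\[ Z(s)=\int\overline\chi\omega K\overline{K_s}\,I_s\,\dd^\times\kappa,\qquad
 I_s(\kappa)=\int z^{2s}\chi(z)\omega(z)\,\delta\widehat{V_0}\big(RQ_0\delta(z-\kappa)\big)\,\dd z, \]
where $\widehat{V_0}$ is the Fourier transform. Clearly $I_s\ll1/(RB)$, which gives the upper bound. The derivative of $\chi\omega$ is $\ll R|Q_1|\delta+1/\delta\ll RB\delta/u$. Hence $RB\,I_0=\chi\omega+O(1/u)$, and so $RB\,Z(0)=\|\omega K\|^2+O(\delta/u)$. The lower bound follows because $u>C_3$.
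\end{proof}

\subsection{Truncating the period}
Fix $V_2\in C_c^\infty(0,\infty)$ with $\sum_\Delta V_2(\Delta y)=1$ for $y>0$, where $\Delta$ runs over $2^\Z$. Put
\[ S(\Delta)=\int_{\SL(2,\Z)\backslash H^+}\Phi(hg_0^{-1})\Psi(h)V_2(\Delta\det h)\,\dd h . \]
By \eqref{eq:RS} and Lemma \ref{lem:Z},
\begin{equation}\label{eq:LS}
 L(1/2+it,\phi\times f)\ll\frac{R^2B}\delta\sum_\Delta|S(\Delta)| .
\end{equation}
With $\mathcal V(s)=\int_0^\infty V_2(y)y^{-s}\dd^\times y$, Mellin inversion gives
\[ S(\Delta)=\frac1{2\pi iR}\int_{(0)}\mathcal V(s)(R^3\Delta)^sL(1/2+it+s,\phi\times f)Z(s)\,\dd s . \]
We move the contour to $\Re s=\pm(1/2+\varepsilon)$, and use \eqref{eq:edge} and $TU\asymp R^2B$. This shows that
\[ \frac{R^2B}\delta S(\Delta)\ll T^\varepsilon\big(R^3\min(\Delta,B^3/\Delta)\big)^{1/2+\varepsilon}. \]
So the terms of \eqref{eq:LS} with $\Delta<M$ or $\Delta>B^3/M$ are acceptable for \eqref{eq:goal}. There are $O(\log T)$ other terms. Theorem \ref{thm:main} is thus reduced to the following statement.

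\begin{proposition}\label{prop:S}
For $M\leq\Delta\leq B^3/M$, we have $|S(\Delta)|^2\ll T^\varepsilon M\delta^2/(RB^2)$.
\end{proposition}

We fix such a $\Delta$ for the rest of the paper.

\section{Applying Sobolev and unfolding}\label{sec:sobolev}

\subsection{The tube}
Let $Y_1,\dots,Y_6$ be the matrices $\delta E_{ij}$ with $i\leq2$, and let $Y_7,Y_8,Y_9$ be $1,\xi,\xi^2$. Define
\[ \cJ=\{J(\tau)=\exp(\tau_1Y_1)\cdots\exp(\tau_9Y_9):\ \tau\in[0,c_0]^9\}. \]
The last rows of $1,\xi,\xi^2$ form a matrix of determinant $\pm1$. Hence $\tau$ is a system of coordinates on $\cJ$, in which the Haar measure is $\asymp\delta^6\dd\tau$. Every $J\in\cJ$ has the form
\begin{equation}\label{eq:J}
 J=z+O(\delta),\qquad z\in\R[\xi],\quad z=1+O(c_0).
\end{equation}

\begin{lemma}\label{lem:sobolev}
There are $O(1)$ packets $\Phi_m$ such that, for all $g\in\GL(3,\R)$,
\[ |\Phi(g)|^2\ll\delta^{-6}\sum_m\int_\cJ|\Phi_m(gJ)|^2\,\dd J. \]
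\end{lemma}

\begin{proof}
Let $\Xi(\tau)=\exp(-\beta\sum_i\tau_i\tr(\xi Y_i))\,\Phi(gJ(\tau))$. Sobolev's inequality in each variable bounds $|\Xi(0)|^2$ by the mean squares of the derivatives $(\prod_{i\in I}\partial_i)\Xi$, for $I\subset\{1,\dots,9\}$. Up to a factor of modulus one, such a derivative is the value at $gJ(\tau)$ of
\[ \prod_{i\in I}\big(\Ad(J_{>i}^{-1})Y_i-\beta\tr(\xi Y_i)\big)\,\Phi,\qquad J_{>i}=\prod_{j>i}\exp(\tau_jY_j). \]
For $i\geq7$ the factor is $\widetilde{Y_i}$, and $\widetilde{Y_7}=0$. For $i\leq6$ we use $J_{>i}\xi J_{>i}^{-1}=\xi+O(\delta)$ and $R\delta^2=1$. They show that the factor is a bounded linear combination of $1$ and the $\delta\widetilde{E_{ab}}$. Now apply Lemma \ref{lem:packet}.
\end{proof}

\subsection{Admissible pairs}
We identify $\R^3$ with the algebra $\mathcal A=\R[x]/(P)$ through the basis $1,x,x^2$. Then $\xi$ is multiplication by $x$, and the columns of $g_0$ are $1,x,Q$. For $F=F_0+F_1x+F_2x^2\in\mathcal A$, put
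\[ \cc_0(F)=F_2,\qquad \ell(F)=\cc_0(FQ),\qquad \rho(F)=|F_1|+|F_2|^{1/2}. \]
The function $\rho$ is subadditive. It satisfies $\rho(FF')\ll\rho(F)+\rho(F')$ for bounded $F,F'$, and $\rho(F^{-1})\ll\rho(F)$ for $F$ near $1$. By \eqref{eq:sizes}, $Q/Q_0=1+O(1/u)$ is a unit and $\rho(Q/Q_0)\ll1/u$.

Any vector $\bb\in\mathcal A$ and any linear form $\cc$ on $\mathcal A$ can be written uniquely as
\[ \bb=FQ,\qquad \cc=\cc_0(G\,\cdot\,),\qquad F,G\in\mathcal A, \]
and then $\cc(\bb)=\ell(FG)$. We use $(\bb,\cc)$ and $(F,G)$ interchangeably. Let $J,J'\in\cJ$ correspond to $z,z'$ in \eqref{eq:J}, and put $J''=JJ'^{-1}$. Then the pair $(J''Q,\cc_0J''^{-1})$ has
\begin{equation}\label{eq:FG}
 F=zz'^{-1}+O(\delta),\qquad G=z'z^{-1}+O(\delta).
\end{equation}
In particular it satisfies
\begin{equation}\label{eq:adm}
 \ell(FG)=1,\qquad F=1+O(c_0),\qquad FG=1+O(\delta).
\end{equation}
We call a pair \emph{admissible} if it satisfies \eqref{eq:adm} with these same absolute implied constants. An admissible pair is \emph{far} if $\rho(F)>C_1/u$, and \emph{near} if $\rho(F)\leq C_2/u$. A pair may be both.

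For $h\in H^+$, let
\[ \cL_h=g_0h^{-1}\Z^3=\Lambda_h\oplus\Z Q, \]
where $\Lambda_h$ lies in the plane spanned by $1$ and $x$. A pair \emph{belongs to} $h$ if $\bb\in\cL_h$ and $\cc(\cL_h)\subset\Z$. Among the admissible pairs belonging to $h$, let
\begin{itemize}
\item $\cN_0(h)$ be the number of far pairs;
\item $\cN_1(h)$ be the number of different $F$ that occur in near pairs;
\item $\cN_2(h)$ be the number of pairs with $F=1$.
\end{itemize}
This is the definition when $\Delta\geq B^{3/2}$. When $\Delta<B^{3/2}$, we replace $F$ by $G$ in the last two items. Put $\cN=\cN_0+\cN_1\cN_2$. The pair $F=G=1$ shows that $\cN\geq1$.

\begin{lemma}\label{lem:restrict}
We have
\[ \int_{H_\Delta}\frac{|\Phi(hg_0^{-1})|^2}{\cN(h)}\,\dd h\ll\frac{T^\varepsilon\delta}{RB^2}. \]
\end{lemma}

\begin{proof}
We insert Lemma \ref{lem:sobolev} and substitute $g=hg_0^{-1}J$. The integral is then
\begin{equation}\label{eq:unfold}
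 \ll\delta^{-6}\sum_m\int|\Phi_m(g)|^2\sum_{\gamma\in\SL(2,\Z)\backslash\SL(3,\Z)}\ \int_{\Omega(\gamma g)}\frac{\dd h}{\cN(h)}\,\dd g .
\end{equation}
Here $g$ runs over the part of $\SL(3,\Z)\backslash\GL(3,\R)^+$ where $\Delta\det g\asymp1$, and $\Omega(g)=\{h\in H^+:g_0h^{-1}g\in\cJ\}$.

We first bound the measure of $\Omega(g)$. If $h_1,h_2\in\Omega(g)$ and $h=h_1^{-1}h_2$, then $g_0hg_0^{-1}$ lies in $\cJ\cJ^{-1}$ and fixes $Q$. By \eqref{eq:J} and \eqref{eq:FG}, it is $1+O(\delta)$. This means that both $h-1$ and $(h-1)\binom{Q_0}{Q_1}$ are $O(\delta)$. So $\Omega(g)$ has measure $O(\delta^4/B^2)$.

Now fix $g$. Let $\gamma_1,\dots,\gamma_n$ represent the cosets for which $\Omega(\gamma_ig)$ is not empty, and choose any $h_i\in\Omega(\gamma_ig)$. We claim that
\begin{equation}\label{eq:three}
 \sum_{i\leq n}\frac1{\cN(h_i)}\leq3 .
\end{equation}
Put $J_i=g_0h_i^{-1}\gamma_ig\in\cJ$. The pairs
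\[ (\bb_j,\cc_j)=(J_j^{-1}Q,\ \cc_0J_j)=(g^{-1}\gamma_j^{-1}x^2,\ \cc_0\gamma_jg) \]
are distinct, since $\SL(2,\Z)$ is the stabilizer of $(x^2,\cc_0)$ in $\SL(3,\Z)$. As $\cL_{h_i}=J_ig^{-1}\Z^3$, the pairs $P_{ij}=(J_i\bb_j,\cc_jJ_i^{-1})$ with $j\leq n$ are $n$ distinct admissible pairs belonging to $h_i$.

The indices with $\cN_0(h_i)\geq n/2$ contribute at most $2$ to \eqref{eq:three}. Let $I$ be the set of the other indices. For $i,i'\in I$ there is a $j$ such that neither $P_{ij}$ nor $P_{i'j}$ is far. By \eqref{eq:FG}, the properties of $\rho$ and the bound $\delta^{1/2}\leq1/u$, the pair $P_{ii'}$ has $\rho(F)\ll C_1/u$. So it is near, if $C_2$ is large enough. Divide $I$ into classes according to the value of $\bb_i$ if $\Delta\geq B^{3/2}$, and of $\cc_i$ otherwise. For every $i\in I$, there are at most $\cN_1(h_i)$ classes, and the class of $i$ has at most $\cN_2(h_i)$ elements. Hence $I$ contributes at most $1$, which proves \eqref{eq:three}.

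It follows that \eqref{eq:unfold} is $\ll(B\delta)^{-2}\sum_m\|\Phi_m\|^2$. We conclude by \eqref{eq:packet}.
\end{proof}

\section{The near pairs}\label{sec:near}

Let $Q^\flat=Q_0+Q_1x$. We attach coordinates $a$, $b$, $v=(v_1,v_2)$ and $w=(w_1,w_2)$ to a pair by
\[ \bb=aQ+v_1Q^\flat+v_2Q_0x,\qquad b=\cc(Q),\qquad w_1=\cc(Q^\flat),\qquad w_2=\cc(Q_0x). \]
Thus $a=\ell(F)$ and $b=\ell(G)$, and the condition $\cc(\bb)=1$ becomes
\begin{equation}\label{eq:det}
 ab+w\cdot v=1 .
\end{equation}
For $h\in H_\Delta$, the lattice $\Lambda_h$ has covolume $\asymp\Delta/B^2$ in the coordinates $v$. A pair belongs to $h$ exactly when $a,b\in\Z$, $v\in\Lambda_h$, and $w$ lies in the dual lattice.

Suppose that an admissible pair has $\rho(F)\ll\sigma$, where $\sigma\geq1/u$. Then
\begin{equation}\label{eq:box}
 a,b\ll B\sigma^2,\qquad v_1=-a+O(1),\quad v_2\ll\sigma,\qquad w_1=b+O(1),\quad w_2\ll B\sigma .
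\end{equation}
Indeed, $\bb/Q_0$ and $G$ are bounded, and $\rho$ is $O(\sigma)$ on both. The coefficients of $\bb$ are $Q_0(a+v_1)$, $Q_1(a+v_1)+Q_0v_2$ and $a$. Also $\cc(1)=G_2$, $\cc(x)=G_1$ and $\cc(x^2)=b-w_1=G_0-p_2G_2$.

\begin{lemma}\label{lem:near}
For $h\in H_\Delta$ we have $\cN_1(h)\cN_2(h)\ll M\Ht(h)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:box} with $\sigma=1/u$, together with Lemma \ref{lem:lattice}(i). Recall that $B/u^2\asymp M^{2/3}$ and $B^2\delta^2\ll M$.

Let $\Delta\geq B^{3/2}$. For a near pair there are $O(B/u^2)$ choices of $a$. Given $a$, the vector $v$ lies in a translate of a fixed rectangle of area $\asymp1/u$. Therefore
\[ \cN_1(h)\ll\frac B{u^2}\Big(1+\frac{B^2}{u\Delta}\Big)\Ht(h)^{1/2}\ll M\Ht(h)^{1/2}. \]
If $F=1$, then $b=1$ and $G=1+O(\delta)$, so that $w_1\ll\delta$ and $w_2\ll B\delta$. As $\Delta\leq B^3/M$, we get
\[ \cN_2(h)\ll(1+\delta^2\Delta/B)\Ht(h)^{1/2}\ll\Ht(h)^{1/2}. \]

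Let $\Delta<B^{3/2}$. Counting $b$ and $w$ in the same way gives
\[ \cN_1(h)\ll\frac B{u^2}\Big(1+\frac\Delta{uB}\Big)\Ht(h)^{1/2}\ll M\Ht(h)^{1/2}. \]
If $G=1$, then $a=1$ and $v_1,v_2\ll\delta$. As $\Delta\geq M$, we get
\[ \cN_2(h)\ll(1+\delta^2B^2/\Delta)\Ht(h)^{1/2}\ll\Ht(h)^{1/2}. \qedhere \]
\end{proof}

\section{The far pairs}\label{sec:far}

The aim of this section is the following estimate.

\begin{lemma}\label{lem:far}
For $h\in H_\Delta$ we have
\[ \int_{[0,1]^2}\cN_0(hh_\theta^{-1})\,\dd\theta\ll T^\varepsilon B^2\delta^2\Ht(h). \]
\end{lemma}

We let $h_\theta$ act on $\mathcal A$ through $g_0h_\theta g_0^{-1}$, and on pairs by $(\bb,\cc)\mapsto(h_\theta\bb,\cc h_\theta^{-1})$. This action fixes $a$ and $b$. It maps the pairs belonging to $h$ onto those belonging to $hh_\theta^{-1}$. Let $\sigma$ be a dyadic parameter with $C_1/u\leq\sigma\ll c_0$. We say that a pair has \emph{size $\sigma$} if it is admissible and $\sigma<\rho(F)\leq2\sigma$.

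\subsection{A Jacobian}

\begin{lemma}\label{lem:jacobian}
For any pair, the set of $\theta\in[0,1]^2$ for which its image under $h_\theta$ has size $\sigma$ has measure $O(\delta^2/(B\sigma^4))$.
\end{lemma}

\begin{proof}
Let $(F,G)$ be the image, and let $\Theta(\theta)\in\R^2$ consist of the coefficients of $1$ and $x$ in $FG$. On the set in question, $\Theta=(1,0)+O(\delta)$. The map $\theta\mapsto h_\theta$ is injective, because the eigenvalues of $\eta/Q_0$ are $O(1/u)$. Moreover, $\Theta$ is a rational function of bounded degree of $h_\theta\in\R+\R\eta$. By B\'ezout's theorem, each point has $O(1)$ preimages at which the Jacobian of $\Theta$ is non-zero. By the change of variables formula, it is enough to show that this Jacobian is $\gg B\sigma^4$ on the set.

In terms of $F$, the identity element of the Lie algebra of $H$ acts by the projection $\varpi F=F-\ell(F)$. The matrix $\eta$ is multiplication by $x$ modulo $Q$, so it acts by $\varpi x\varpi$. Both operators are symmetric for the form $\ell(FG)$. So the derivative of $FG$ along either operator $Y$ is $(YF)G-F(YG)$. This gives
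\[ \partial_{\theta_0}(FG)=D_0,\qquad Q_0\,\partial_{\theta_1}(FG)=D_1-\ell(x)D_0, \]
where
\[ D_0=\ell(G)F-\ell(F)G,\qquad D_1=xD_0+\ell(xG)F-\ell(xF)G . \]
The term $\ell(x)D_0$ does not affect the Jacobian. Neither $D_0$ nor $D_1$ changes when $(F,G)$ is replaced by $(F/F_0,F_0G)$, so we may evaluate them with $F_0=1$.

Put $\vartheta=\sigma+1/(u\sigma)$, so that $\vartheta\ll c_0+1/C_1$. From $FG=1+O(\delta)$ and $\delta\leq u^{-2}$ we get
\[ G=1-F_1x+(F_1^2-F_2)x^2+O(\vartheta\sigma^2). \]
The values of $\ell$ at $1,x,x^2,x^3$ are $1$, $Q_1$, $Q_0-p_2$ and $-p_2Q_1-p_3$. Hence, by \eqref{eq:sizes},
\begin{align*}
 \ell(F)/Q_0&=F_2+O(\vartheta\sigma^2), & \ell(xF)/Q_0&=F_1+O(\vartheta\sigma),\\
 \ell(G)/Q_0&=F_1^2-F_2+O(\vartheta\sigma^2), & \ell(xG)/Q_0&=-F_1+O(\vartheta\sigma).
\end{align*}
It follows that
\begin{align*}
 D_0/Q_0&=\big(F_1^2-2F_2+O(\vartheta\sigma^2)\big)+\big(F_1^3+O(\vartheta\sigma^3)\big)x+O(\sigma^4)x^2,\\
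 D_1/Q_0&=\big(-2F_1+O(\vartheta\sigma)\big)+\big(F_1^2-2F_2+O(\vartheta\sigma^2)\big)x+O(\sigma^3)x^2 .
\end{align*}
The Jacobian is therefore
\[ Q_0\big((F_1^2-2F_2)^2+2F_1^4+O(\vartheta\sigma^4)\big). \]
The sum of the first two terms is $\asymp\sigma^4$. This proves the lemma if $c_0$ is small and $C_1$ is large.
\end{proof}

We next count the pairs belonging to $h$ whose image under some $h_\theta$ has size $\sigma$. In the coordinates $v$ we have
\[ \frac\eta{Q_0}=\begin{pmatrix}-Q_1/Q_0&-1\\1/Q_0&0\end{pmatrix}. \]
So $h_\theta^{\pm1}$ has bounded entries, and its lower left entry is $O(1/B)$. Note that $B\sigma^2\gg1$. Applying \eqref{eq:box} to the image, we see that the original pair satisfies \eqref{eq:det} and
\begin{equation}\label{eq:box2}
 a,b\ll B\sigma^2,\qquad v_1\ll1+|a|,\quad v_2\ll\sigma,\qquad w_1\ll1+|b|,\quad w_2\ll B\sigma .
\end{equation}
Moreover $v\neq0$ and $w\neq0$. Otherwise $F$ or $G$ would be a scalar for the image, and this would force $\rho(F)\ll\delta^{1/2}\leq1/u$.

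\subsection{The case $ab\neq0$}
Here $v$ and $w$ determine $a$ and $b$ in $O(T^\varepsilon)$ ways, by \eqref{eq:det} and the divisor bound. By \eqref{eq:box2}, $v$ and $w$ lie in rectangles whose areas, divided by the respective covolumes, are of order
\[ n_1=B^3\sigma^3/\Delta\qquad\text{and}\qquad n_2=\sigma^3\Delta . \]
We have $n_1n_2=(B\sigma^2)^3\gg1$. Also $n_1,n_2\geq\sigma^3$, because $1\leq\Delta\leq B^3$. By Lemma \ref{lem:lattice}(i), the number of pairs is
\begin{equation}\label{eq:nonzero}
 \ll T^\varepsilon(n_1+n_1^{1/2})(n_2+n_2^{1/2})\Ht(h)\ll T^\varepsilon n_1n_2\sigma^{-3/2}\Ht(h)=T^\varepsilon B^3\sigma^{9/2}\Ht(h).
\end{equation}

\subsection{The case $ab=0$}
Now $w\cdot v=1$. So if $d$ is the covolume of $\Lambda_h$ in the coordinates $v$, then $v$ and $v'=d(-w_2,w_1)$ form a basis of $\Lambda_h$. By \eqref{eq:box2}, $v$ and $v'$ lie in centred rectangles whose sides are of order
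\begin{align*}
 &(1,\sigma)\quad\text{and}\quad(dB\sigma,\,dB\sigma^2) &&\text{if }a=0,\\
 &(B\sigma^2,\sigma)\quad\text{and}\quad(dB\sigma,\,d) &&\text{if }b=0 .
\end{align*}
In each case the two rectangles are homothetic, and Lemma \ref{lem:lattice}(ii) allows $O(B\sigma^2\Ht(h))$ bases. There are $O(B\sigma^2)$ choices of $(a,b)$. So the number of pairs is
\begin{equation}\label{eq:zero}
 \ll B^2\sigma^4\Ht(h).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:far}]
Multiply \eqref{eq:nonzero} and \eqref{eq:zero} by the bound $\delta^2/(B\sigma^4)$ of Lemma \ref{lem:jacobian}, and sum over the $O(\log T)$ values of $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Cauchy's inequality and Lemma \ref{lem:restrict},
\[ |S(\Delta)|^2\ll\frac{T^\varepsilon\delta}{RB^2}\int_{H_\Delta}|\Psi(h)|^2\big(\cN_0(h)+\cN_1(h)\cN_2(h)\big)\,\dd h . \]
By Lemmas \ref{lem:near} and \ref{lem:cusp}, the term $\cN_1\cN_2$ contributes $O(T^\varepsilon M\delta)$ to the integral. For the term $\cN_0$ we insert Lemma \ref{lem:flow} and replace $h$ by $hh_\theta^{-1}$. This changes only the constants in the definition of $H_\Delta$. By Lemmas \ref{lem:far} and \ref{lem:cusp} and by \eqref{eq:sizes}, the contribution is
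\[ \ll\int_{H_\Delta}\big(|\Psi(h)|^2+|\Psi'(h)|^2\big)\int_{[0,1]^2}\cN_0(hh_\theta^{-1})\,\dd\theta\,\dd h\ll T^\varepsilon B^2\delta^3\ll T^\varepsilon M\delta . \]
Hence $|S(\Delta)|^2\ll T^\varepsilon M\delta^2/(RB^2)$, which is Proposition \ref{prop:S}. Inserting this into \eqref{eq:LS} gives \eqref{eq:goal}, and therefore \eqref{eq:main}. Finally, \eqref{eq:uniform} follows because $(T/U)^{3/4}\leq T^{9/10}$ and $U\leq T$. \qed

\end{document}
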